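\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\blowup}{\overline{\bC P^2}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\title{On connected sums of elliptic surfaces and their blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent
{\bf Abstract:} {\sl We prove a uniqueness theorem for connected sum
decompositions in dimension four. Let $Z=E(m)\# E(n)$, with $m\equiv 2$ and
$n\equiv 0$ modulo $3$. Every smooth decomposition of $Z$ into two summands
with $b^+>0$ induces the given splitting of $H^2(Z,\bZ_3)$.

The proof uses a new $\bZ_3$--valued invariant of four--manifolds with even
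$b^+$, the $e$--invariant of a three--dimensional moduli space of
$SO(3)$--monopoles. It also restricts the embedded spheres and the
diffeomorphisms of all blowups of $Z$.}

\bigskip

\centerline{\bf Sur les sommes connexes de surfaces elliptiques et leurs
\'eclat\'ees}

\bigskip
\noindent
{\bf R\'esum\'e:} {\sl Soit $Z=E(m)\# E(n)$, avec $m\equiv 2$ et $n\equiv 0$
modulo $3$. Toute d\'ecomposition lisse de $Z$ en deux facteurs \`a $b^+>0$
induit le scindage donn\'e de $H^2(Z,\bZ_3)$. La preuve repose sur un nouvel
invariant \`a valeurs dans $\bZ_3$, construit \`a l'aide des monop\^oles
$SO(3)$.}

\bigskip
\noindent
{\bf Version fran\c{c}aise abr\'eg\'ee:}
Les invariants de Donaldson et de Seiberg--Witten d'une somme connexe de deux
vari\'et\'es \`a $b^+>0$ sont nuls. Pour les monop\^oles $SO(3)$, le
param\`etre de recollement est une sph\`ere $S^3$, dont nous d\'etectons la
parall\'elisation modulo $3$. Soient $m\equiv 2$ et $n\equiv 0$ modulo $3$.

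\medskip
\noindent
{\bf Th\'eor\`eme 1.} {\it Si $E(m)\# E(n)=Y_1\# Y_2$ avec $b^+(Y_i)>0$, les
deux d\'ecompositions induisent, \`a l'ordre pr\`es, le m\^eme scindage de la
cohomologie modulo $3$.}

\medskip
\noindent
{\bf Th\'eor\`eme 2.} {\it Dans une \'eclat\'ee de $E(m)\# E(n)$, toute
sph\`ere lisse de carr\'e $-1$ est congrue modulo $3$, au signe pr\`es, \`a une
classe exceptionnelle. Tout diff\'eomorphisme pr\'eserve la cohomologie modulo
$3$ de chacun des deux facteurs elliptiques.}

\bigskip\bigskip

Kotschick \cite{K} showed that blowing up cannot make a numerical Godeaux
surface diffeomorphic to a rational one, nor produce a $(-1)$--sphere in the
homology of the minimal model. Behind these results is the question whether a
smooth $4$--manifold remembers a connected sum decomposition. For the
decomposition of an algebraic surface of non--negative Kodaira dimension into
its minimal model and copies of $\blowup$, the answer in cohomology is yes
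\cite{FM}.

If two summands have $b^+>0$, the Donaldson and Seiberg--Witten invariants
vanish, and the answer can be no. Let $E(n)$, $n\geq 1$, be the simply connected
elliptic surface with a section and Euler number $12n$. Then $E(1)\# E(n)$ is a
connected sum of projective planes \cite{Mo}, and every automorphism of its
intersection form is induced by a diffeomorphism \cite{W}. We show that other
sums behave quite differently. Throughout, $m$ and $n$ are positive integers with
$$m\equiv 2,\qquad n\equiv 0 \pmod 3 .$$

\begin{thm}
Suppose that $E(m)\# E(n)=Y_1\# Y_2$ smoothly, with $b^+(Y_i)>0$. Then, after
renumbering,
$$H^2(Y_1,\bZ_3)=H^2(E(m),\bZ_3),\qquad H^2(Y_2,\bZ_3)=H^2(E(n),\bZ_3)$$
as subspaces of the cohomology of the sum, and $b^+(Y_1)\equiv 2m-1 \pmod 6$.
\end{thm}

For example, by the theorems of Donaldson, Rokhlin and Freedman, it follows that
in any decomposition of $K3\# E(6j)$ into two summands which are not homotopy
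spheres, these are homeomorphic to $K3$ and $E(6j)$.

We fix notation for the blowups $Z_k=E(m)\# E(n)\# k\blowup$. Let $H_1$, $H_2$
be the second cohomology groups of $E(m)$, $E(n)$, and $E_1,\dots,E_k$ the
exceptional classes. The reductions modulo $3$ of
$H_1,H_2,\bZ E_1,\dots,\bZ E_k$ are called the {\sl blocks}. Let
$S_i,F_i\in H_i$ be the classes of a section and a fibre. Their orthogonal
complement $N_i\subset H_i$ is even and unimodular, of rank at least $20$. Put
$$x_1=S_1-(2m-3)F_1,\qquad x_2=S_2-(2n-3)F_2,$$
and $x_i(v)=x_i+v-\frac12v^2F_i$ for $v\in N_i$. Let $\cS$ be the set of classes
$$\Lambda=\pm x_1(v_1)\pm x_2(v_2)\pm E_1\pm\dots\pm E_k .$$
For any class $\Lambda$ we write $w=\Lambda+w_2$ modulo $2$. The signature is
denoted by $\sigma$.

Below we construct, for certain pairs $(Z,\Lambda)$, a diffeomorphism invariant
$e(Z,\Lambda)\in\bZ_3$, defined up to sign. It has two properties.
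\begin{itemize}
\item[(A)] For $\Lambda\in\cS$, the invariant $e(Z_k,\Lambda)$ is defined and
non--zero.
\item[(B)] Suppose that $e(Y_1\# Y_2,\Lambda)\neq 0$, and that each $Y_i$ carries
a class $h_i$ with $h_i^2=0$ and $w\cdot h_i=1$. Then $b^+(Y_1)$ is odd and
$(\Lambda|_{Y_1})^2\equiv\sigma(Y_1)\pmod 3$.
\end{itemize}

\begin{proof}[Proof of Theorem 1]
We first prove the following statement for all $k$.
\begin{itemize}
\item[$(*)$] Let $Z_k=Y_1\# Y_2$ with $b^+(Y_i)>0$. Suppose that for some
$\Lambda\in\cS$ the class $w$ is non--zero on both $Y_i$. Then $H^2(Y_1,\bZ_3)$
is a sum of blocks, $\sigma(Y_1)$ is congruent modulo $3$ to the sum of the
corresponding signatures, and $b^+(Y_1)$ is odd.
\end{itemize}

Since $b^+(Y_i)>0$, there is a class on $Y_i$ of non--negative square which pairs
oddly with $w$. Blow up each $Y_i$ four more times, and add the new exceptional
classes to $\Lambda$. Then $w$ vanishes on the new classes, and the four squares
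theorem provides classes $h_i$ as in (B). The number
$(\Lambda|_{Y_1})^2-\sigma(Y_1)$ is unchanged. By (A) and (B) it is divisible by
$3$, and $b^+(Y_1)$ is odd.

The class $w$ depends only on the $v_i$ modulo $2$, so we can give the $v_i$ any
residues modulo $3$. Let $\pi$ be the orthogonal projection of $H^2(Z_k,\bZ_3)$
onto $H^2(Y_1,\bZ_3)$. We have shown that $\Lambda\cdot\pi\Lambda=\sigma(Y_1)$ in
$\bZ_3$ for all $\Lambda\in\cS$. Varying the signs shows that $x\cdot\pi y=0$ for
any two different terms $x$, $y$ of $\Lambda$. The $x_i(v)$ span $H_i$ modulo
$3$, so $\pi$ preserves each block.

Consider the block $H_i$, and drop the index. Modulo $3$ we have
$x(v)=x+v+v^2F$, so the function
$$2\,v\cdot\pi x+\bigl(v\cdot\pi v+2v^2\,x\cdot\pi F\bigr)
+2v^2\,v\cdot\pi F+(v^2)^2\,F\cdot\pi F$$
vanishes on $N/3N$. Write it as a reduced polynomial in coordinates $t_r$ which
diagonalize the form. The monomials $t_r^2t_s^2$ give $F\cdot\pi F=0$, and the
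monomials $t_r^2t_s$ give $\pi F\perp N$. The remaining terms give
$\pi x\perp N$ and $\pi|_N=a$, where $a=x\cdot\pi F$. Hence $\pi F=aF$ and
$\pi x=ax+cF$ for some $c$. As $\pi^2=\pi$, we get $a\in\{0,1\}$ and $c=0$.
So the image of $\pi$ is a sum of blocks. Finally,
$x_1(v)^2=6-5m\equiv\sigma(E(m))$, and similarly for the other blocks. This
proves $(*)$.

Now let $k=0$ and $r=b_2(Z_0)\geq 56$. We check the hypothesis of $(*)$. Suppose
that $B=H^2(Y_2,\bZ_2)$ has dimension at most $r/2$. As $(v_1,v_2)$ varies modulo
$2$, the class $w$ takes $2^{r-4}$ values. For $\beta\in H^2(Z_0,\bZ_2)$, the
function $\beta\cdot w$ is a polynomial of degree at most $2$ in $(v_1,v_2)$.
Because the quadratic forms $\frac12v_i^2$ are non--degenerate, it vanishes
identically only for $\beta=0$ and $\beta=F_1+F_2$. The non--degenerate subspace
$B$ contains some other $\beta$. For this one, $\beta\cdot w=1$ for at least a
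quarter of the values of $w$. Since $2^{r-6}>2^{r/2}$, one of these values lies
outside $B$. It is non--zero on both $Y_i$.

There are only two blocks, so $(*)$ gives the splitting. In particular
$b_2(Y_1)=b_2(E(m))$, and the remaining assertions of $(*)$ determine $b^+(Y_1)$
modulo $6$. The proof will be complete once (A) and (B) are established by the
following Lemmas.
\end{proof}

Let $X$ be a closed, oriented, simply connected Riemannian $4$--manifold. Choose
a $Spin^c$ structure $W^\pm$ and a $U(2)$--bundle $E$, with fixed connections on
their determinants. Put $V^\pm=W^\pm\otimes E$ and
$$\Lambda=c_1(W^+)+c_1(E),\qquad p=p_1(\su(E)).$$
Then $w=w_2(\su(E))$, and $V^\pm$ and $\su(E)$ depend only on $(\Lambda,p)$. We
use the $SO(3)$--monopole equations of \cite{PT}, \cite{OT}, \cite{FL} in the form
\begin{equation}\label{mono}
D_A\psi+b(\psi)=0,\qquad (F_A^+)_0=\mu(\psi)+q(\psi).
\end{equation}
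Here $A$ is a connection on $E$ with the given determinant, $\psi$ is a section of
$V^+$, and $\mu(\psi)$ is the component of $\psi\otimes\psi^*$ in
$\Lambda^+\otimes\su(E)$. The perturbations $b$ and $q$ are smooth
$SU(E)$--equivariant bundle maps, with $b$ real linear and $q$ real quadratic and
small. They need not respect the action of the circle on $\psi$.

The group of gauge transformations of determinant $1$ acts freely on the pairs
with $\psi\neq 0$. Let $\cB$ be the quotient, and $\xi$ the index bundle over
$\cB$ of the linearized equations. It is the sum of the index bundle of the
anti--self--duality equation, of real rank $\delta$, and that of the Dirac
operator, of complex rank $\iota$. Thus it is orientable \cite{Dor}, and its rank
is
$$d=\delta+2\iota,\qquad \delta=-2p-3(1+b^+),\qquad
\iota=\tfrac14(p+\Lambda^2-\sigma).$$
Note that
\begin{equation}\label{cong}
d\equiv 1+b^+\pmod 2,\qquad 2d\equiv\Lambda^2-\sigma\pmod 3 .
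\end{equation}
A solution of {\sl level} $\ell$ is a solution for $(\Lambda,p+4\ell)$. Passing to
level $\ell$ lowers $\delta$ by $8\ell$ and $d$ by $6\ell$.

\begin{lem}
Suppose that $b^+\geq 2$, $w\neq 0$, $\delta\leq -2$ and $d\leq 4$. For generic
data the solutions of \eqref{mono} form a closed oriented $d$--manifold
$M\subset\cB$, with $TM=\xi|_M$. Two choices of data give manifolds joined by a
compact oriented cobordism over $\cB$, whose tangent bundle is identified
compatibly with $\xi+\bR$.
\end{lem}
\begin{proof}
The Weitzenb\"ock formula and the inequality $|\mu(\psi)|\geq c|\psi|^2$ give
$\Delta|\psi|^2\leq C|\psi|^2-c'|\psi|^4$. So $\psi$ and $F_A^+$ are uniformly
bounded, and so is the energy $\int|F_A|^2$. The Uhlenbeck compactness theorem
\cite{FL}, \cite{T2} now says that any sequence of solutions has a subsequence
converging modulo gauge, off a finite set, to a solution of some level
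$\ell\geq 0$, and converging everywhere if $\ell=0$. Its local arguments are not
affected by $b$ and $q$, which are terms of order zero, of no higher degree than
those already present.

Solutions with $\psi=0$ are anti--self--dual connections. There are none of any
level $\ell\geq 0$ along a generic path of metrics, because $\delta\leq-2$,
$b^+\geq 2$ and $w\neq 0$; see \cite[Section 4.3]{DK}.

If $\psi\neq 0$, then it is non--zero on a dense open set, by unique
continuation. The real linear $SU(2)$--equivariant endomorphisms of $\bC^2$ are
the quaternions, and they carry a non--zero vector to any other. So, at a point
where $\psi\neq 0$, the values $b(\psi)$ and $q(\psi)$ can be varied arbitrarily.
An element of the cokernel of the linearization which is orthogonal to these
variations vanishes on an open set, and hence everywhere, again by unique
continuation. By the Sard--Smale theorem the solutions with $\psi\neq 0$ are
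regular, for generic data and for generic paths. It suffices here to vary $b$ and
$q$ in a given open set. Since $d+1-6<0$, there are no solutions of positive
level, and compactness follows.
\end{proof}

The proof shows that one may use any data for which there are no solutions of
positive level and none with $\psi=0$. The set of solutions is then compact, and
$M$ is obtained from it by an arbitrary small transverse perturbation. For $d=0$
we denote by $P(X,\Lambda)$ the signed number of points of $M$. For $d=3$ we use
the following congruence.

\begin{lem}
Suppose that $d=3$ and $b^+\equiv 2\pmod 3$. If $U$ is a closed oriented
$4$--manifold mapping to $\cB$, then $p_1(\xi)[U]\equiv 0\pmod 3$.
\end{lem}
\begin{proof}
There is a universal bundle $\mathbb E$ over $X\times U$, whose determinant is
pulled back from $X$. Put $y=p_1(\su(\mathbb E))$. Then
\begin{align*}
ch(\su(\mathbb E)\otimes\bC)&=3+y+y^2/12,\\
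ch(\mathbb E)\exp(c_1(W^+)/2)&=\exp(\Lambda/2)\,(2+y/4+y^2/192).
\end{align*}
Let $s=y^2[X\times U]$ and $u=y[pt\times U]$. By the families index theorem, the
two summands of $\xi$ have Pontryagin numbers
$$-\frac s6-(1+b^+)u\qquad\text{and}\qquad
\frac s{96}+\frac{\Lambda^2-\sigma}{16}\,u .$$
In their sum the factor $3$ disappears from the denominators:
$$p_1(\xi)[U]=-\frac5{32}\,s+\Bigl(\frac{\Lambda^2-\sigma}{16}-(1+b^+)\Bigr)u .$$
The coefficient of $u$ is divisible by $3$ in $\bZ[\frac12]$, by \eqref{cong} and
the hypothesis on $b^+$.

To see that $3$ divides $s$, give $X\times U$ a product $Spin^c$ structure, and
couple its Dirac operator to $\su(\mathbb E)\otimes\bC$. On a $4$--manifold the
class $\hat A\exp(c_1/2)$ is defined over $\bZ[\frac12]$, because $p_1=3\sigma$.
So the index, which is an integer, equals $s/12$ modulo $\bZ[\frac12]$.
\end{proof}

Assume the hypotheses of Lemmas 1 and 2. Assume also that $M$ bounds a compact
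oriented $4$--manifold $U$ over $\cB$; this will be so in our examples. The
identification $TM=\xi|_M$ makes $\xi+\bR-TU$ a class in $KO(U,M)$, and we define
$$e(X,\Lambda)=p_1(\xi+\bR-TU)[U,M]\in\bZ_3 .$$
Two choices of $U$ fit together to a closed manifold $U'$, and the two values
differ by $p_1(\xi)[U']-3\sigma(U')\equiv 0$. The cobordisms of Lemma 1 contribute
nothing. Thus $e$ is a diffeomorphism invariant of $(X,\Lambda)$, up to the sign
coming from the orientation of $\xi$. The number $p$ is omitted from the notation
for $P$ and $e$, as it is determined by $\Lambda$ and $d$.

\begin{lem}
Let $X=E(r)\# k\blowup$ with $r\geq 2$, and define $x(v)$ as above, starting from
$x=S-(2r-3)F$. Let $\Lambda=\pm x(v)\pm E_1\pm\dots\pm E_k$ and $p=2-3r$. Then
$w\neq 0$, $\delta=-4$, $d=0$, the bundle $E$ is a sum of line bundles, and
$P(X,\Lambda)=\pm 1$.
\end{lem}
\begin{proof}
Every isometry of $H^2(E(r),\bZ)$ which fixes $F$ and has real spinor norm $1$ is
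induced by a diffeomorphism; see \cite{L}, and \cite{Bo} for $r=2$. This applies
to the unipotent isometry
$$z\mapsto z+(z\cdot F)v-(z\cdot v)F-\tfrac12v^2(z\cdot F)F,$$
which takes $x$ to $x(v)$. The reflections in the $E_i$ are also induced by
diffeomorphisms, and conjugating $V^\pm$ changes $\Lambda$ to $-\Lambda$. So we
may assume that $\Lambda=x-\sum E_i$.

Regard $X$ as a complex surface, blown up away from the section. Put
$L=\cO(S-(r-1)F)$. Take the canonical $Spin^c$ structure and
$E=\underline{\bC}\oplus L$, with integrable connections on the determinants. Then
$\Lambda=L-K_X$ and $p=L^2$ are as required, $w\cdot F=1$, $\delta=-4$ and
$\iota=2$. The direct images of $\cO(-S)$ on the base $\bC P^1$ are $0$ and
$\cO(-r)$. So those of $L^{-1}$ are $0$ and $\cO(-1)$, and
\begin{equation}\label{acyc}
H^*(X,L^{-1})=0 .
\end{equation}

Set $b=q=0$, and choose a K\"ahler metric in the class $\omega_0+tF$, with $t$
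large. We use the following description of the solutions \cite{OT}, \cite{T1}. The
connection $A$ defines a holomorphic structure $\mathcal E$ with determinant $L$.
If $\psi=0$, then $\mathcal E$ is polystable. Otherwise $\psi$ amounts to a
holomorphic section of either $\mathcal E$ or $\mathcal E^*\otimes K_X$. The
solutions with $\psi\neq 0$ correspond bijectively to the isomorphism classes of
those pairs for which the divisorial part $D$ of the zero locus has degree less
than half the degree of the bundle.

Consider a solution of level $\ell\geq 0$, so that $c_2(\mathcal E)=-\ell$. The
degree of $\mathcal E^*\otimes K_X$ is negative, which excludes the second kind of
section. If $\psi=0$, it also shows that $H^2(\mathcal E)=0$, and then
$\mathcal E$ has a section because its Euler characteristic is $2+\ell$. In all
cases there is an exact sequence
$$0\to\cO(D)\to\mathcal E\to\mathcal I_T\otimes L(-D)\to 0,$$
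with $T$ finite, $D\geq 0$ and $\deg D\leq\frac12\deg L<t$. So $D$ is contained in
fibres. Now
$$-\ell=D\cdot S-D^2+\operatorname{length}(T)$$
is a sum of three non--negative terms, which must all vanish. By Zariski's lemma
$D=0$. By \eqref{acyc} the sequence splits. As $\cO\oplus L$ is unstable, there is
exactly one solution: it has level $0$, and is given by the section $(1,0)$ of
$\cO\oplus L$.

The linearized operator at this solution is the folded Dolbeault complex of the
evaluation map $End_0\,\mathcal E\to\mathcal E$. This map is onto with kernel
$L^{-1}$. By \eqref{acyc} the complex is acyclic, so the solution is regular.
\end{proof}

To study a connected sum $Y_1\# Y_2$ we give it a round neck $[-R,R]\times S^3$,
on which the determinant connections are flat and $b$ and $q$ vanish. The scalar
curvature of the neck is positive, so $|\psi|$ decays exponentially towards its
middle. Hence the energy of solutions is bounded independently of $R$. As
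$R\to\infty$, a subsequence of any sequence of solutions converges, off a finite
set, to a pair of solutions on the $Y_i$ with cylindrical ends. These are
asymptotic to the trivial solution on $S^3$, and their moduli spaces have the same
expected dimensions $d_i$ as on the closed manifolds. If $\ell\geq 0$ instantons
are lost, at points or on the neck, then
\begin{equation}\label{sum}
d_1+d_2=d-3-6\ell .
\end{equation}

Write $\chi=\frac12(1+b^+)$. Since $\chi(E(r))=r$, property (A) follows from
Lemma 3 and the next Lemma.

\begin{lem}
For $i=1,2$ let $(X_i,\Lambda_i)$ satisfy $b^+\geq 2$, $w\neq 0$, $d=0$ and
$\delta\leq-4$. Suppose that $\chi(X_1)+\chi(X_2)\equiv 2\pmod 3$, and that the
bundle $E$ on $X_2$ is a sum of line bundles. Then
$e(X_1\# X_2,\Lambda_1+\Lambda_2)$ is defined, and equals
$$\pm(\chi(X_2)-1)\,P(X_1,\Lambda_1)\,P(X_2,\Lambda_2).$$
\end{lem}
\begin{proof}
The sum has $d=3$, $\delta\leq-5$ and $b^+\equiv 2\pmod 3$. Choose generic data on
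the two manifolds with cylindrical ends. Neither has solutions of positive level.
The levels of the two parts of a limit add up to $\ell\geq 0$, so both are $0$.
Thus nothing is lost in the limit, and both parts are regular solutions with
$\psi\neq 0$.

Let $\cC_i$ be the space of configurations on the $i$--th cylindrical manifold,
including those with $\psi=0$, modulo gauge transformations asymptotic to $1$. The
group $SU(2)$ acts on it, and there is an equivariant index bundle $\xi_i$ of rank
$3$. The solutions form finitely many free orbits. Each has a sign, which compares
the orientation of $\xi_i$ with that of $SU(2)$.

At the trivial solution on the neck, the linearized equations are the sum of the
anti--self--duality operator and of the Dirac operator of the cylinder, which is
invertible. So the unobstructed gluing theorem \cite[Chapters 3 and 4]{DF} applies
in the same way as for instantons. For large $R$ it shows that $M$ has one
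component $SU(2)$ for each pair of orbits, oriented by the product of their signs.
Gluing a hemisphere with its trivial solution instead shows that the signed number
of orbits in $\cC_i$ is $P(X_i,\Lambda_i)$.

Fix a solution in $\cC_1$ and an orbit of solutions $O\subset\cC_2$. Cutting off
and splicing with the fixed solution maps any compact subset of $\cC_2$ to $\cB$,
for large $R$. By excision, $\xi$ pulls back to $\xi_1+\xi_2-\su(2)=\xi_2$. On $O$
the splicing map is $C^1$--close to the gluing map, so $TM=\xi$ corresponds to the
equivariant identification $TO=\xi_2$. It remains to compute the contribution of
$O$ inside $\cC_2$.

Let $A$ be a connection preserving a splitting $E=L_1\oplus L_2$, and $\psi_1$ a
non--zero section of $W^+\otimes L_1$. The diagonal circle in $SU(2)$ fixes
$(A,0)$, and rotates the disc $\{(A,z\psi_1):|z|\leq 1\}$ with weight $1$. Join
$(A,\psi_1)$ to $O$ by a path along which $\psi\neq 0$. Taking orbits gives an
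equivariant map
$$U=SU(2)\times_{S^1}D^2\longrightarrow\cC_2,\qquad \partial U=O .$$
In particular $M$ bounds over $\cB$, and $e$ is defined.

The class $\xi_2+\bR-TU$ is induced from a class in $KO_{S^1}(D^2,S^1)$. Suppose
that the virtual representation at the centre of the disc has weights $j$ with
complex multiplicities $n_j$. Restriction to the centre is an isomorphism from
$H^4_{S^1}(D^2,S^1)$ to $H^4_{S^1}(pt)=\bZ a^2$. So the equivariant relative
Pontryagin class is $\sum j^2n_j$ times the product of $a$ and the Thom class.
Since $a$ restricts to a generator on $SU(2)/S^1$, we obtain
$$p_1(\xi_2+\bR-TU)[U,O]=\pm\sum j^2n_j,$$
with a sign depending only on the orientation of $O$.

At $(A,0)$, the representation $\xi_2$ is the index on the closed manifold $X_2$
plus $\su(2)$. The tangent space of $U$ is $\su(2)/\bR$ plus a line of weight $1$.
The Dirac index has weights $\pm 1$ and total multiplicity $\iota$. The
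anti--self--duality index has a trivial part of real rank $-2\chi(X_2)$, and a
part of weight $2$, whose multiplicity is therefore $\frac12\delta+\chi(X_2)$.
Using $\delta+2\iota=0$, we find
$$\sum j^2n_j=\iota+4\bigl(\tfrac12\delta+\chi(X_2)\bigr)-1
\equiv\chi(X_2)-1\pmod 3 .$$
Summing over the components of $M$ proves the Lemma.
\end{proof}

\begin{lem}
Property {\rm (B)} holds.
\end{lem}
\begin{proof}
Suppose that the conclusion fails. By \eqref{cong}, no bundle on $Y_1$ then has
$d_1=0$. By \eqref{sum}, every limit has a part of negative expected dimension.
This does not yet show that $M$ is empty for long necks. The square of
$\Lambda|_{Y_i}$ can be very negative, and the part in question can be an
anti--self--dual connection with $\psi=0$. Such a solution is fixed by the gauge
transformation $-1$, and cannot be removed by an equivariant perturbation. We
remove it after adjoining square roots, which multiplies $e$ by a power of $2$.

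{\sl The extended equations.}
Fix generic metrics on the $Y_i$. The existence of $h_i$ implies $b^+(Y_i)>0$ and
$w|_{Y_i}\neq 0$. So all anti--self--dual connections on $Y_i$ are regular and
irreducible, and they remain irreducible on every open set
\cite[Section 4.3]{DK}.

Represent each $h_i$ by $N$ disjoint connected surfaces, with $N$ to be chosen.
Call these $2N$ surfaces $\Sigma_j$. Choose compact tubular neighbourhoods
$\nu_j$, and functions $0\leq\beta_j\leq 1$ with disjoint supports, equal to $1$
near $\nu_j$. Fix $\epsilon>0$ smaller than the energy of an instanton on $S^4$.
Put $\kappa_j(A)=\kappa(\int\beta_j|F_A|^2)$, where $\kappa$ is a cutoff function
equal to $1$ below $\epsilon/2$ and to $0$ above $\epsilon$.

Let $\cL_j$ be the determinant line bundle of the operators $\bar\partial_A$ on
$E|_{\Sigma_j}$. Their index is odd, because $w\cdot h_i=1$, so $-1$ acts on
$\cL_j$ by $-1$. We choose gauge equivariant smooth functions of $A|_{\nu_j}$,
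$$s_j(A)\in\cL_j^2,\qquad
t_j(A)\in Hom\bigl(\cL_j,\Gamma_{\nu_j}(V^-)\bigr),$$
where $\Gamma_{\nu_j}$ denotes the sections supported in $\nu_j$. On both targets
$-1$ acts trivially. Hence, working in a high Sobolev norm, we can extend any
smooth value at an irreducible connection by a bump function on a slice. We take
$s_j$ and $t_j$ in a Banach space of rapidly convergent series of such terms,
whose values at each irreducible connection are dense. They vanish at reducible
connections. We require $|s_j|\leq 1$, and that the $C^1$ and Sobolev norms of
$t_j(A)$, formed with $A$, are at most $1$.

Introduce variables $z_j\in\cL_j$, and consider
\begin{equation}\label{ext}
\begin{gathered}
D_A\psi+b(\psi)=\sum_j\kappa_j(A)\,t_j(A)z_j,\\
(F_A^+)_0=\mu(\psi)+q(\psi),\qquad z_j^2=s_j(A).
\end{gathered}
\end{equation}
The new terms have disjoint supports. So the maximum principle bounds $\psi$, and
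the energy is at most a constant $C$ independent of $N$ and $R$.

{\sl Limits.}
Take a sequence of solutions of \eqref{ext}, and pass to a subsequence along which
each $\kappa_j$ converges. If the limit of $\kappa_j$ is positive, there is no
bubbling near $\nu_j$, and the convergence there is strong. Let $J$ be the set of
those $j$ for which, in addition, the limit connection is irreducible on $\nu_j$.
Then the limit solves \eqref{ext} with the following changes. The variables, terms
and equations with $j\notin J$ are omitted. If $j\in J$ and the support of
$\beta_j$ contains a bubble point, then $\kappa_j(A)$ is replaced by some positive
constant, which we treat as a further unknown. There are at most $\ell$ such
constants. Each $z_j$ comes with one equation, and does not change the index.

For generic $(b,q,s,t)$, these limit systems are regular at all solutions with
$(\psi,z)\neq 0$. Indeed, the gauge group acts freely there. Consider an element of
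the cokernel which is orthogonal to all variations of the data. Varying $s_j$ shows
that its component in $\cL_j^2$ vanishes. Varying $t_j$ shows that its spinor
component vanishes on $\nu_j$ whenever $z_j\neq 0$. So the non--local terms drop
out of the adjoint equation, and unique continuation applies. If $\psi\neq 0$, we
conclude by varying $b$ and $q$ outside the neck, as in Lemma 1. If $\psi=0$, the
adjoint equation decouples. The spinor component then vanishes because some
$z_j\neq 0$, and the other component vanishes because $A$ is a regular
anti--self--dual connection. On $Y_1\# Y_2$ itself the case $\psi=0$ does not
occur, and the same argument applies to generic paths of data.

A limit on $Y_i$ with $(\psi,z)=0$ is an anti--self--dual connection at which
$s_j$ vanishes for at least $N-2C/\epsilon$ values of $j$. The dimensions of the
moduli spaces of anti--self--dual connections of energy at most $C$ are bounded.
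So for large $N$ and generic $s_j$ there are no such limits.

Now let $R\to\infty$, using generic data on $Y_1\# Y_2$ which converge to the
chosen data on the $Y_i$. Suppose that \eqref{ext} had solutions for arbitrarily
large $R$. Let $r_i$ be the number of unknown constants in the limit system on
$Y_i$. By regularity $d_i+r_i\geq 0$. But $r_1+r_2\leq\ell$, and
$d_1+d_2=-6\ell$ by \eqref{sum}. This forces $\ell=0$ and $d_1=d_2=0$, which is
impossible. So \eqref{ext} has no solutions for some $R$.

{\sl Comparison with $e$.}
Fix this $R$, and join the data by a generic path to data with all $t_j=0$. The
limit systems of level $\ell\geq 1$ have dimension at most $4-6\ell+\ell<0$. So the
solutions along the path form a compact set, lying in the total space of
$\bigoplus\cL_j$ over $\cB$. Their index bundle is
$$\xi'=\xi+\sum_j(\cL_j-\cL_j^2),\qquad
p_1(\xi')=p_1(\xi)-3\sum_jc_1(\cL_j)^2 .$$
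Thus Lemma 2 holds for $\xi'$, and the definition of $e$ gives a cobordism
invariant $e'$ of the perturbed solution sets. At one end of the path $e'=0$.

At the other end, the solution set is $M'=\{z_j^2=s_j\}$ over $M$, where the $s_j$
have been perturbed into general position. Let $U$ bound $M$ over $\cB$. Extend the
$s_j$ over $U$ in general position, and define $U'$ by the same equations. Then
$\partial U'=M'$, the projection $U'\to U$ has degree $2^{2N}$, and the relative
class $\xi'+\bR-TU'$ is the pullback of $\xi+\bR-TU$. Hence
$2^{2N}e=e'=0$, contradicting $e\neq 0$.
\end{proof}

This completes the proof of Theorem 1.

The closest earlier result is Bauer's connected sum theorem \cite{B} for the stable
cohomotopy invariants of \cite{BF}. For a sum of two manifolds it detects the
framing of the circle of gluing parameters of abelian monopoles. Our invariant is
modelled on this, with the circle replaced by $SU(2)$. Bauer's theorem shows that
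$Z_k$ has non--trivial invariants when $m$ and $n$ are even. However, the classes
which carry them lie in the span of $F_1$, $F_2$ and the $E_i$, and they do not
determine the splitting. To our knowledge, Theorem 1 is the first result which
recovers the cohomology of the summands, with any coefficients, for a simply
connected sum of two manifolds with $b^+>0$.

The gluing parameter for instantons gives rise to the $2$--torsion invariants of
Fintushel and Stern \cite{FS} and Sasahira \cite{S}. The description of the
$e$--invariant by a relative characteristic number is that of Conner and Floyd
\cite{CF}. In Lemma 5, the dimension count follows Donaldson's vanishing theorem
\cite[Section 9.3]{DK}, the energy cutoffs come from \cite{Dor} and \cite{FL}, and
the square roots play the role of the multivalued perturbations of \cite{FO}.
Non--abelian monopoles are usually studied through the fixed points of a circle
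action, as in \cite{PT}, \cite{FL}, and they have recently been used to prove the
simple type conjecture \cite{HLW}. Here we break the circle symmetry, and for this
reason we need no analysis of the lower strata of the Uhlenbeck compactification.

The proof of Theorem 1 also gives an analogue for connected sums of Theorem 2 of
\cite{K}. In particular, no class of square $-1$ in $H_1\oplus H_2$ is represented
by a smooth sphere in any blowup.

\begin{thm}
Let $C\in H^2(Z_k,\bZ)$ be represented by a smoothly embedded sphere.
\begin{itemize}
\item[(a)] If $C^2=-2$, then $C$ is congruent modulo $3$ to a class in $H_1$, to a
class in $H_2$, or to some $\pm E_i\pm E_j$.
\item[(b)] If $C^2=-1$, then $C$ is congruent modulo $3$ to some $\pm E_i$.
\item[(c)] If $C^2\geq 0$, then $C^2=0$ and $C$ is divisible by $3$.
\end{itemize}
Moreover, modulo $3$, every self--diffeomorphism of $Z_k$ preserves $H_1$ and $H_2$
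and permutes the classes $\pm E_i$.
\end{thm}
\begin{proof}
(a) The reflection $\rho(z)=z+(z\cdot C)C$ is induced by a diffeomorphism. Modulo
$2$, the class $\rho(w)$ is $w$ or $w+C$. So we can choose $\Lambda\in\cS$ such that
$w$ is non--zero on both $\rho(H_1)$ and $\rho(H_2)$. Apply $(*)$ to the images of
the standard decompositions which separate $E(m)$ from $E(n)$. Modulo $3$, it shows
that $\rho(H_1)$, $\rho(H_2)$ and $\rho(H_1\oplus\bZ E_i)$ are sums of blocks.
Taking orthogonal complements and comparing ranks, we see that $\rho$ permutes the
$\pm E_i$ and preserves $H_1$ and $H_2$. Now choose $z$ in a block with
$z\cdot C\not\equiv 0$. Then $C\equiv\pm(\rho(z)-z)$, which proves (a).

(b) Tube the sphere to the exceptional sphere of one more blowup, and apply (a).

(c) Tube the sphere to $C^2+1$ new exceptional spheres, and apply (b).

Finally, let $f$ be induced by a self--diffeomorphism. By (b) it permutes the
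$\pm E_i$ modulo $3$. The class $w$ takes $2^{r-4}$ values, all in a space of
dimension $r=12m+12n-4$. At most $2^{12m-2}+2^{12n-2}+r$ of them lie, modulo $2$, in
a single one of the groups $f(H_1)$, $f(H_2)$, $f(\bZ E_i)$. So some $w$ is non--zero
on two of these groups. We can then distribute the exceptional summands between
$E(m)$ and $E(n)$ so that the image decomposition satisfies the hypothesis of $(*)$.
Thus, modulo $3$, the sum of $f(H_1)$ and some of the $f(\bZ E_i)$ is a sum of
blocks. It follows that $f(H_1)$ is a sum of blocks orthogonal to all the $E_i$.
Since $m\neq n$, it is $H_1$, and then $f$ preserves $H_2$ as well.
\end{proof}

For instance, in $K3\# E(3)$ the sum of a $(-2)$--curve in the first summand and a
fibre of the second is represented by a smooth torus, but not by a smooth sphere in
any blowup.

We do not know whether the splitting is unique over $\bZ$. The argument does not
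apply to $K3\# K3$, where the hypothesis of Lemma 2 fails. Nor does it decide
whether the sum of two simply connected numerical Godeaux surfaces is a sum of
projective planes, since the coefficient $\chi-1$ in Lemma 4 vanishes for surfaces
of geometric genus zero.

\end{document}
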